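\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Diff}{\mathrm{Diff}^1(M)}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\C}{\mathcal C}
\newcommand{\J}{\mathcal J}
\newcommand{\F}{\mathcal F}
\newcommand{\PP}{\mathcal P}
\newcommand{\B}{\mathbb B}
\newcommand{\hG}{\widehat G}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\begin{document}
\title{Non-wandering sets with interior in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a $C^1$-generic diffeomorphism of a closed connected three-manifold whose non-wandering set has non-empty interior is transitive, as conjectured by Abdenur, Bonatti and D\'iaz. The proof rests on a result valid in all dimensions and with no assumption on the center: generically, the closure of a strong unstable leaf contained in a partially hyperbolic set contains the whole unstable manifold of a periodic point.
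\end{abstract}

\section{Introduction and Main Theorem}

Throughout, $M$ is a closed connected Riemannian manifold of dimension $d\ge2$, and $\Diff$ carries the $C^1$ topology. A property is \emph{generic} if it holds on a residual subset of $\Diff$. The recurrence of a diffeomorphism $f$ takes place in its non-wandering set $\Omega(f)$, and it is natural to ask how large this set can be. For a transitive map it is the whole manifold, while for a non-transitive Axiom A map it is nowhere dense. F. Abdenur, C. Bonatti and L. D\'iaz \cite{ABD} conjectured that generically nothing lies in between: \emph{if $\Omega(f)$ has non-empty interior, then $f$ is transitive.}

For generic $f$, an interior point of $\Omega(f)$ belongs to a homoclinic class with interior, and such a class has a dominated splitting \cite{ABD}. The conjecture holds on surfaces \cite{ABCD}. In higher dimension, what is known depends on the type of the splitting.

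\begin{itemize}
\item[-] {\it Two uniform bundles}. The conjecture is proved in \cite{ABD} for tame diffeomorphisms, and for partially hyperbolic ones having both a strong stable and a strong unstable bundle. The second case uses accessibility, so both bundles are needed.

\item[-] {\it One-dimensional extreme bundles}. R. Potrie and M. Sambarino \cite{PoS} showed that a one-dimensional extreme bundle of a class with interior is uniformly hyperbolic. This settles the case where both extreme bundles are lines. Potrie \cite{Po} extended this study to classes that are Lyapunov stable for $f$ and $f^{-1}$.

\item[-] {\it One-dimensional center}. Here the strong unstable laminations are well understood. S. Crovisier, Potrie and Sambarino \cite{CPS} proved that typically there are finitely many minimal ones. Building on this and on work of A. Avila, Crovisier and A. Wilkinson \cite{ACW2}, Crovisier and Potrie \cite{CP} recently proved that generically both strong foliations are minimal unless there is a trapping region. Outside the Anosov case their conclusion is robust. This improves on \cite{BDU}. These arguments use that the center is a line.
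\end{itemize}

In dimension three, the remaining case is a class with one uniformly hyperbolic line bundle and a two-dimensional complementary bundle that does not split. We settle it.

\begin{maintheorem}
Let $\dim M=3$. For generic $f\in\Diff$, if $\Omega(f)$ has non-empty interior then $f$ is transitive.
\end{maintheorem}

Most of the work goes into the next result, which holds in every dimension. A compact invariant set $K$ has a \emph{strong unstable bundle} if it has a dominated splitting $T_KM=E^{uu}\oplus E^{cs}$ with $E^{uu}\ne0$ uniformly expanded. Nothing is assumed about $E^{cs}$.

\begin{theorem}\label{t.leaves}
For generic $f\in\Diff$ the following holds. If $K$ is a compact invariant set with a strong unstable bundle, then there are finitely many hyperbolic periodic points $p_1,\dots,p_k$ such that the closure of every strong unstable leaf contained in $K$ contains one of the unstable manifolds $W^u(p_i)$.
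\end{theorem}

\begin{corollary}\label{c.leaves}
Let $f$ be generic and let $Q$ be a quasi-attractor with a strong unstable bundle.
\begin{enumerate}
\item $Q$ has finitely many connected components, and every strong unstable leaf of $Q$ is dense in its component. In particular, if $f$ is transitive and $M$ has a strong unstable bundle, the strong unstable foliation is minimal.
\item If $Q$ is also a quasi-attractor for $f^{-1}$, then $Q=M$.
\end{enumerate}
\end{corollary}

\begin{remark}
The proof gives the conjecture in any dimension when the class with interior has an extreme bundle that is one-dimensional or uniformly hyperbolic. In dimension four, only a splitting into two planes is left.
\end{remark}

Our starting point is an argument of P. Carrasco and D. Obata \cite[Lemma 3.1]{CO}. In the skew product of \cite{BeC}, strong unstable curves run quickly across a fiber coordinate. By choosing nested subcurves, they find in each such curve an orbit that eventually stays in a good region, where the center has invariant cones. This is related to the property SH of \cite{PuS}, but the center need not be uniformly expanded in that region.

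We create this situation near an arbitrary map, by $C^1$-small perturbations of high frequency. The position along a strong unstable curve then acts as a control. Section~\ref{s.one} uses it to obtain a dominated splitting into lines along the selected orbits. Section~\ref{s.next} uses it to remove zero exponents, and Section~\ref{s.fill} to displace a leaf in one further expanding direction at a time. The linear algebra in the first step is Millionshchikov's method of rotations \cite{Mi}. Random perturbations in this spirit go back to Moreira and Yoccoz \cite{MY}, and were used to build blenders in \cite{ACW1}. A single perturbation that acts on all strong unstable leaves appears in \cite{CPS}.

We do not prove the conjecture in full in dimension four or more. We also do not know whether the conclusion of Theorem~\ref{t.leaves} holds on an open and dense set.

\section{Preliminaries}

We collect the known results that we use, and then some estimates along dominated orbits. Balls are denoted by $\B(x,r)$ and the length of a curve by $|I|$. We write $a\asymp b$ if $a/b$ is bounded above and below. In a dominated splitting the strongest bundle is written first.

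\subsection{Generic dynamics}

A \emph{trapping region} is an open set $V$ with $f(\overline V)\subset V$. A \emph{quasi-attractor} is a chain recurrence class with a basis of neighborhoods that are trapping regions.

\begin{theorem}\label{t.generic}
For generic $f$, the following hold for both $f$ and $f^{-1}$.
\begin{enumerate}
\item Periodic points are hyperbolic and dense in $\Omega(f)$ \cite{Pugh}. A chain recurrence class containing a periodic orbit is the homoclinic class of that orbit \cite{BC}.
\item For $x$ in a residual subset of $M$, $\omega(x)$ is a quasi-attractor \cite{BC}.
\item A homoclinic class with non-empty interior has a non-trivial dominated splitting \cite{ABD,Po}.
\item If such a class has a dominated splitting $F\oplus E$ with $\dim F=1$, then $F$ is uniformly expanded \cite{PoS}.
\end{enumerate}
\end{theorem}

We also use Katok's closing lemma \cite{Ka,BP}. Let $f$ be $C^2$ and let $\mu$ be an ergodic hyperbolic measure. Then some $z\in\operatorname{supp}\mu$ is a limit of hyperbolic periodic points that have the index of $\mu$ and local stable manifolds of uniform size. Their orbits, with the forward iterates of these local manifolds, can be taken in any given neighborhood of $\operatorname{supp}\mu$.

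Finally we use the Lov\'asz local lemma \cite{AS}. Suppose that each of finitely many events has probability at most $p$ and is independent of the family of all the others except at most $D$. If $ep(D+1)\le1$, then with positive probability none of them occurs.

\subsection{Strong unstable manifolds}\label{ss.setting}

See \cite{HPS,BDV} for the facts in this subsection. The strong unstable leaves of a set $K$ vary continuously, so the closure of a leaf contained in $K$ is a union of leaves. Quasi-attractors and maximal invariant sets of trapping regions contain the leaves of their points.

Until the end of Section~\ref{s.fill} we fix the following data:
\begin{itemize}
\item compact sets $U\subset U_1\subset U_2$, each in the interior of the next;
\item a narrow cone field $\C^u$ of dimension $u$ on a neighborhood of $U_2$, and a wider one $\C^u_+$;
\item an open set $\U_0\subset\Diff$ and constants $1<\lambda<L$.
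\end{itemize}
We assume that every $g\in\U_0$ satisfies $\|Dg^{\pm1}\|\le L$ and, near $U_2$, strictly preserves all cones between $\C^u$ and $\C^u_+$ and expands their vectors by at least $\lambda$. We denote by $K_g$ the maximal invariant set of $g$ in $U$.

Suppose that the maximal invariant set in a compact set $G$ has a dominated splitting into lines $E_1\oplus\dots\oplus E_d$, with $E_1,\dots,E_j$ uniformly expanded. Then every point $x$ whose backward orbit lies in $G$ has strong unstable manifolds
\[
W_1(x)\subset\dots\subset W_j(x),\qquad \dim W_k(x)=k.
\]
Each is the union of the forward images of local manifolds at the preimages of $x$.

\subsection{Some estimates for dominated orbits}\label{ss.cones}

Let $\Lambda$ be a compact invariant set with a splitting as above. There are a neighborhood $G_*$ of $\Lambda$ and, near $\overline{G_*}$, arbitrarily narrow cone fields $\C_k$ around $E_1\oplus\dots\oplus E_k$ that are strictly invariant for all nearby maps. A $k$-dimensional disc is \emph{admissible} if it is tangent to $\C_k$. There is $r_0>0$ such that, for all nearby maps, $W_j(x)$ contains an admissible disc of radius $r_0$ centered at $x$ whenever the backward orbit of $x$ lies in $G_*$.

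Let $s_1(x,n)\ge\dots\ge s_d(x,n)$ be the singular values of $Df^n(x)$.

\begin{lemma}\label{l.est}
Let $f$ be a $C^2$ map preserving these cones. There are $C,c>0$ and $\tau<1$ such that the following hold for orbit segments in $G_*$.
\begin{enumerate}
\item[(a)] We have $s_k(x,m+n)\asymp s_k(x,m)s_k(f^mx,n)$ and $s_{k+1}(x,n)\le C\tau^ns_k(x,n)$. The conorm of $Df^n$ on an admissible $k$-plane is $\asymp s_k(x,n)$.
\item[(b)] If $\sum_{t\le n}d(f^tx,f^ty)\le1$, then $s_k(x,n)\asymp s_k(y,n)$.
\item[(c)] Suppose that $h\sum_{t\le n}s_{k+1}(y,t)\le c$. Then every admissible $k$-disc of radius $Ch$ centered within $h$ of $y$ contains a point $x$ with
\[
d(f^tx,f^ty)\le Ch\,s_{k+1}(y,t),\qquad 0\le t\le n.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Item (a) is the usual consequence of cone invariance. For (b), the product $s_1\cdots s_k$ is comparable to the Jacobian along any admissible $k$-plane. Transport two such planes along the two orbits. At time $t$ their distance is at most $C\tau^t+C\sum_{i\le t}\tau^{t-i}d(f^ix,f^iy)$. This is summable, and the logarithm of the Jacobian is Lipschitz.

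For (c), take locally invariant plaques $\Pi_t$ through $f^ty$, of uniform size and dimension $d-k$, tangent to the complementary cones \cite[Theorem 5.5]{HPS}. The disc meets $\Pi_0$ at a point $x$, joined to $y$ in $\Pi_0$ by a path of length at most $Ch$. While the iterates of this path are short they remain in the plaques, so by (b) the $t$-th one has length at most $Ch\,s_{k+1}(y,t)$. For small $c$ these lengths have a small sum, and the estimate follows by induction on $t$.
\end{proof}

\section{Creating domination: sieves of level one}\label{s.one}

An \emph{arc} is a compact $C^1$ immersed curve. The distance between two arcs is the infimum, over homeomorphisms between them, of the largest distance in $\mathbb PTM$ between corresponding tangent lines. The $r$-neighborhood of a family $\J$ of arcs is denoted by $\J^r$. A set is \emph{$r$-inside} another if its $r$-neighborhood is contained in it.

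\begin{definition}\label{d.sieve}
A \emph{sieve of level $j$} on an open set $\U\subset\U_0$ consists of a family $\J$ of arcs, a compact set $\hG$ of lines in $\C^u_+$ with projection $G\subset U_2$, a compact set $Z\subset M$, an open set $H\subset M$, and constants $N,r$. Arcs of $\J^r$ have length in $[r,1]$, and every $g\in\U$ satisfies the following.
\begin{enumerate}
\item[(S1)] The maximal invariant set in $G$ has a dominated splitting into lines $E_1\oplus\dots\oplus E_d$, with $E_1,\dots,E_j$ uniformly expanded. Every line whose full orbit stays in $\hG$ is $E_1$.
\item[(S2)] Every $J\in\J^r$ either is \emph{terminal}, meaning that it has a point $r$-inside $H$, or has four subarcs, its \emph{children}, at distance at least $r$ from each other and from the ends of $J$. For each child $I$ we have $g^N(I)\in\J^{r/2}$, and the tangent lines of $I,\dots,g^N(I)$ are $r$-inside $\hG$.
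\item[(S3)] Two children are \emph{blue}: the iterates $g(I),\dots,g^N(I)$ are at distance at least $r$ from $Z$. Two are \emph{red}: the same holds except for one iterate, which is $r$-inside $Z$.
\end{enumerate}
\end{definition}

If these conditions hold for one map $g$, with margins $2r$ and with $g^N(I)\in\J$, then they hold near $g$. We shall always verify them in this way.

Repeatedly passing to the $N$-th image of a child produces a \emph{chain}, which stops if it reaches a terminal arc. The part of the first arc that is mapped onto the arc reached after $k$ steps is a \emph{descendant of depth $k$}. For a prescribed sequence of colors, if no terminal arc is met, there are $2^k$ such descendants. Their lengths and mutual distances are at least $rL^{-kN}$.

An arc of $\J^r$ is \emph{unstable} if all its backward iterates are tangent to $\hG$. It then lies in $W_1(x)$ for each of its points $x$. By (S1), there is at most one line at a point whose backward orbit stays in $\hG$, and it depends continuously on the point. Hence the last arcs of longer and longer chains have a subsequence converging to an unstable arc.

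\begin{proposition}\label{p.one}
Every non-empty open subset of $\U_0$ contains a non-empty open set $\U$ carrying a sieve of level $1$ with the following properties. For $g\in\U$ we have $H\cap K_g=\emptyset$, and every strong unstable leaf contained in $K_g$ contains an arc of $\J^r$.
\end{proposition}

We start with the linear algebra. Given a weight $w>1$ and a complete flag $\F$ in a Euclidean space, take coordinates in an adapted orthonormal basis and put
\[
\C^a_k(\F)=\Big\{v:\ \max_{i>k}w^i|v_i|\le a\max_{i\le k}w^i|v_i|\Big\}.
\]

\begin{lemma}\label{l.linear}
For small $\eta>0$ there are $\nu$ and $w$ with the following property. Let $N\ge\nu$, let $A_0,\dots,A_{N-1}$ satisfy $\|A_t^{\pm1}\|\le L$, and let $\F$ be a flag. Then there are $Q_0,\dots,Q_{\nu-1}$ with $\|Q_t-I\|\le 2d\eta$ such that
\[
P=A_{N-1}\cdots A_\nu\,(A_{\nu-1}Q_{\nu-1})\cdots(A_0Q_0)
\]
maps $\C^1_k(\F)$ into $\C^{1/2}_k(P\F)$ for every $k<d$.
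\end{lemma}

Note that $\nu$ and $w$ do not depend on $N$.

\begin{proof}
Let $A=A_{N-1}\cdots A_0$. The Jacobian of $A$ on a $k$-plane is at least $\|\wedge^kA\|$ times the cosine of the angle, in $\wedge^k$, between that plane and the top singular $k$-plane. Flags for which no such cosine vanishes are open and dense. By compactness there are $c=c(\eta)>0$ and a rotation $O$ with $\|O-I\|\le\eta$ such that the Jacobians $J_k$ of $A$ on the spaces of $O\F$ satisfy $J_k\ge c\|\wedge^kA\|$.

Let $D_t=\operatorname{diag}(e^{-\eta},\dots,e^{-d\eta})$ in an orthonormal basis adapted to $A_{t-1}\cdots A_0O\F$. Put $Q_0=D_0O$, and $Q_t=D_t$ for $t>0$. In bases adapted to $\F$ and $P\F$, the matrix $P$ is upper triangular, and its diagonal entries $d_k$ satisfy
\[
|d_k/d_{k+1}|=e^{\eta\nu}J_k^2/(J_{k-1}J_{k+1})\ge c^2e^{\eta\nu}.
\]
Fix $\nu$ so that this is at least $4$.

We have $P=A\Psi$ with $\|\Psi\|$ bounded in terms of $\nu$. Considering minors, for $i>k$ we get
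\[
|d_1\cdots d_{k-1}P_{ki}|\le\|\wedge^kP\|\le C|d_1\cdots d_k|,
\]
with $C$ independent of $N$. Thus $|P_{ki}|\le C|d_k|$. Take $w=3dC$ and $|v|_w=\max w^i|v_i|$. Then $w^k|(Pv)_k-d_kv_k|\le|d_k||v|_w/3$. So the image of $\C_k^1(\F)$ has aperture at most $\frac14\cdot\frac{4/3}{2/3}=\frac12$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.one}]
Take a smooth $f$ in the given open set and a small $\eta$, with $\nu,w$ as in Lemma~\ref{l.linear}. Choose $\eps_1$ so that $\C_k^{1/2}(\F)\subset\C_k^{2/3}(\F')$ whenever $\F,\F'$ are $\eps_1$-close. Put $\sigma=(2L)^{-2\nu}$.

We will choose constants $q$ and then $T$, and we set $S=10L^q$ and $R=T^3$. The scale $\rho$ is chosen last, and $o(1)$ refers to $\rho\to0$. At this scale, a fixed number of iterates of $f$ are affine up to $o(1)$.

Take a maximal $R\rho$-separated set of \emph{sites}. A \emph{mark} at a site $z$ consists of a \emph{center} $a_z\in\B(z,2R\rho)$, a flag $\F_z$ at $a_z$, and a label in $\{1,2,3,4\}$. The center $a_z$ is \emph{kept} if
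\[
d(f^ta_z,a_{z'})>S\rho\quad\text{whenever } |t|\le q\text{ and }(t,z')\ne(0,z).
\]
Its \emph{core} is the closed ball of radius $\sigma\rho$ around it. A point is \emph{clean} if it is farther than $2\rho$ from all centers.

\step{Step 1: avoiding the centers.} There are $t_*,\ell_*,c_*$, independent of $q,T$ and the marks, with the following property. Let $D$ be a disc of radius $\ell\rho$, where $\ell_*\le\ell\le c_*R$, tangent to $\C^u_+$ and with iterates near $U_2$. It may be a $u$-dimensional disc iterated by any map of $\U_0$, or a nearly straight arc iterated by $f$. Then $D$ contains a disc that is clean at times $1,\dots,t_*$ and whose $t_*$-th image has radius $2\ell\rho$.

Indeed, for $c_*$ small in terms of $t_*$, each of these iterates meets at most $C$ of the balls $\B(a_z,2\rho)$. Pulled back to $D$, the intersections have diameter at most $C\rho$. For large $\ell_*$, some subdisc of radius $\ell\rho/(C't_*)$ misses them all. It suffices to take $\lambda^{t_*}\ge2C't_*$.

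Fix $q\ge\nu$ with $\sigma\lambda^q\ge10\ell_*$.

\step{Step 2: hitting the cores.} A \emph{request} consists of three things. The first is a geodesic segment $\gamma$ of radius $c_*R\rho$, with direction in $\C^u_+$, whose midpoint $x$ stays in $U_2$ for $T+q$ iterates. The others are a flag at $f^Tx$ and a label.

We claim that for $T$ large and all small $\rho$, the marks can be chosen so that every request is \emph{served}. This means that there is $y$ in the middle half of $\gamma$ such that:
\begin{itemize}
\item $y,\dots,f^{T-1}y$ are farther than $3\rho$ from all centers;
\item $f^Ty$ is within $\sigma\rho/8$ of a kept center that has the requested label and a flag $\eps_1/2$-close to the requested one.
\end{itemize}
It is enough to serve, with the constants $4\rho$, $\sigma\rho/16$ and $\eps_1/4$, a net of requests. The net has precision $\sigma\rho L^{-T}/100$ for segments and $\eps_1/4$ for flags. Choose the marks independently and uniformly at random. In this step, $C$ and $c$ do not depend on $T$ or $\rho$.

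Fix a request, and let $\Gamma$ be the $T$-th image of the middle half of $\gamma$. It is nearly straight. Choose $m\ge c|\Gamma|/(R\rho)\ge c\lambda^T$ subarcs $\Gamma_i$ of length $R\rho$, at mutual distance at least $10R\rho$. Let $z_i$ be a site within $R\rho$ of the midpoint of $\Gamma_i$. Let $\mathcal N_i$ be the set of sites within $3R\rho$ of $f^t(\Gamma_i)$ for some $-T\le t\le q$. Then $\#\mathcal N_i\le CT$.

For each $t\ne0$ in this range, at most $C$ indices $i$ have $f^t(\Gamma_i)$ within $3R\rho$ of $z_i$. This is because $f^t$ multiplies distances along $\Gamma$ by a factor bounded away from $1$. Discard these indices. On the remaining ones, the relation $z_{i'}\in\mathcal N_i$ defines a directed graph of out-degree at most $CT$. So there is a set $I$ of at least $cm/T$ indices such that $z_{i'}\notin\mathcal N_i$ for distinct $i,i'\in I$.

Condition on the marks at all sites other than the $z_i$ with $i\in I$. Call a point of $\Gamma$ \emph{spoiled} if, at some time $-T\le t\le q$, it comes within $2S\rho$ of one of the centers already determined. At each time, the corresponding iterate of $\Gamma$ has length at least $cR\rho$, and a proportion at most $C/R$ of it is that close to a center. So the spoiled proportion of $\Gamma$ is at most $CT/R=C/T^2$. The arcs $\Gamma_i$ with $i\in I$ make up a proportion at least $c/T$ of $\Gamma$. Thus for large $T$ at least half of them contain an unspoiled point $y_i$.

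With probability at least $cR^{-d}$, the mark at $z_i$ has its center within $\sigma\rho/16$ of $y_i$, the right label and a suitable flag. In that case the center is kept and $f^{-T}y_i$ serves the request. Indeed, the centers already determined are far from the orbit segment of $y_i$. The other centers indexed by $I$ are far from it by the choice of $I$. The center $a_{z_i}$ is far from it at times $t\ne0$, because of the indices we discarded.

These trials are independent, so the request fails with probability at most $\exp(-c\lambda^TT^{-3d-1})$. Its failure depends only on sites within $CL^{T+q}R\rho$ of the first $T+q$ iterates of $x$. Hence it shares sites with at most $e^{CT}$ requests of the net. The local lemma proves the claim.

\step{Step 3: the perturbation.} Put $N=q+T_0+T$, where $T_0=t_*\lceil\log_2(c_*R/\ell_*)\rceil$. For each kept center apply Lemma~\ref{l.linear} to $\F_z$ and $A_t=Df(f^ta_z)$. This gives matrices $Q_{z,t}$ and a product $P_z$.

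The sets $f^t\B(a_z,\rho)$, for $a_z$ kept and $0\le t<\nu$, are pairwise disjoint. Let $\varphi$ be supported in the balls $\B(f^ta_z,L^{-\nu}\rho)$, and equal to $Q_{z,t}$ in exponential coordinates on the balls of half that radius. We can take $\varphi$ within $C\eta$ of the identity in the $C^1$ topology, with $C$ depending only on $M$. So $g=f\circ\varphi$ lies in the given open set if $\eta$ is small.

A point in the support of $\varphi$ has visited some ball $\B(a_z,\rho)$ at one of the last $\nu$ times, counting the present. Points of a core undergo all the $Q_{z,t}$, by the choice of $\sigma$, and they are clean at times $1,\dots,q$. It follows that, if $x$ is in the core of $a_z$ and avoids the balls $\B(a_{z'},\rho)$ at times $1,\dots,N-1$, then
\begin{equation}\label{e.block}
Dg^N(x)=P_z+o(1).
\end{equation}

\step{Step 4: the sieve.} Let $H$ be the set of points that leave $U_1$ under $f$ within $N+q$ iterates. For small $\rho$ it is disjoint from $K_{g'}$ for all $g'$ near $g$. Let $Z$ be the union of the cores with label $3$ or $4$.

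Let $\J$ consist of the arcs of radius $\sigma\rho/4$, centered within $\sigma\rho/4$ of a kept center $a_z$ and tangent to $\C^u\cap\C_1^{3/4}(\F_z)$, whose tangent directions have diameter at most $\theta$ in the Hilbert metric of the convex cone $\C^1_1(\F_z)$. The small constant $\theta$ is chosen after $N$ and before $\rho$, and $r$ is chosen after $\rho$.

Let $J\in\J^r$ be non-terminal, so that its iterates stay in $U_2$. Iterate its middle half $q$ times, and then apply Step 1 repeatedly. At time $q+T_0$ we obtain an arc of radius $c_*R\rho$ that has been clean since time $1$. For small $\theta$ it is within $\sigma\rho L^{-T}/100$ of a geodesic segment. Request the flag $P_z\F_z$ with each of the four labels. This gives four subarcs of $J$, clean at times $1,\dots,N-1$, whose $N$-th images have radius $\sigma\rho/4$ and lie in four different cores.

By \eqref{e.block}, these images are tangent to the cones $\C_1^{3/4}(\F_{z'})$ of the new centers. A linear map sending $\C_1^1(\F_z)$ into $\C_1^{2/3}(\F_{z'})$ contracts the Hilbert metric by a uniform factor. So the tangent directions of each image have diameter at most $\theta$, and the images belong to $\J$. Labels $1,2$ give the blue children, and labels $3,4$ the red ones.

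Call a point $x$ in the core of $a_z$ \emph{regular} if three conditions hold. Its first $N$ iterates stay in $U_2$. They are at distance at least $3\rho/2$ from all centers at times $1,\dots,N-1$. Finally, $g^Nx$ lies in a core whose flag is $\eps_1$-close to $P_z\F_z$. Let $\hG$ consist of the lines spanned by $Dg^t(x)v$, where $x$ is regular, $0\le t\le N$ and $v\in\C^u_+\cap\C^1_1(\F_z)$. Then (S2) and (S3) hold for small $r$.

A full orbit in $G$ visits the cores exactly every $N$ steps, and does so at regular points. By \eqref{e.block} and Lemma~\ref{l.linear}, all the cones $\C^1_k(\F_z)$ are strictly invariant along it. This gives (S1). The line $E_1$ is expanded because it dominates the others and $\C^u$ is expanded.

\step{Step 5: the leaves.} Let $g'$ be near $g$ and let $W\subset K_{g'}$ be a leaf. Apply Step 1 repeatedly in a backward iterate of $W$. We find a disc of radius $c_*R\rho$ in $g'^{-T}(W)$ whose last $T_1$ preimages are clean, where $T_1$ is large and independent of $\rho$. Along most of these preimages $Dg'$ is close to $Df$. By cone contraction, the tangent planes of the disc are as nearly constant as we wish. So the disc contains an arc as straight as we wish. Request a flag whose first line is the direction of the $T$-th image of this arc. The result is an arc of $\J^r$ in $W$.
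\end{proof}

\section{Removing zero exponents: sieves of higher level}\label{s.next}

From now on we also carry a finite set $\PP$ of hyperbolic periodic points, a union of orbits, with continuations $p_g$ on the open set under consideration. Initially $\PP=\emptyset$. An open set $B\subset M$ is a \emph{target} for $g$ if it meets $W^u(p_g)$ for every $p\in\PP$. Put
\[
B_g=B\cup(M\setminus K_g).
\]
A compact subset of $B_g$ is contained in $B_{g'}$ for all $g'$ close to $g$.

\begin{definition}
An open set $H$ is an \emph{exit for $(G,j)$} on $\U$ if the following holds. For every $g_0\in\U$ and every target $B$ for $g_0$ there is $n_0$ such that, for all $g$ near $g_0$, all $x\in H$ with backward orbit in $G$, and all $n\ge n_0$, the manifold $g^n(W_j(x))$ meets $B_g$.
\end{definition}

This property persists when $\PP$ is enlarged, $G$ is reduced or $j$ is increased. The set $H$ of Proposition~\ref{p.one} is an exit, since it is disjoint from $K_g$.

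\begin{proposition}\label{p.next}
Let $\Sigma$ be a sieve of level $j<d$ on $\U$, with $H$ an exit for $(G,j)$. After enlarging $\PP$, there is a sieve $\Sigma'$ of level $j+1$ on a non-empty open set $\U'\subset\U$, with $\hG'\subset\hG$, such that:
\begin{enumerate}
\item[(i)] $H'$ is an exit for $(G,j)$.
\item[(ii)] There is $n_1$ such that one of the following holds for each $g\in\U'$ and $J\in\J^r$. Either some point of $J$ stays in $G$ until it enters $H'$, or some subarc of $J$ stays tangent to $\hG$ until it becomes an arc of $(\J')^{r'}$. In both cases this takes at most $n_1$ iterates.
\item[(iii)] We have $G'\subset G_*$ and $\hG'\subset\C_1$, with $G_*,\C_k,r_0$ as in \S\ref{ss.cones} for all maps of $\U'$. A backward orbit in $G$ whose most recent points lie in $G'$ for long enough is contained in $G_*$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take a smooth $f\in\U$ and let $\Lambda$ be its maximal invariant set in $G$. Some of the sets below may be empty, which does no harm. Choose $G_*$ and the cones so that $\overline{G_*}$ is covered by finitely many charts in which $\C_1$ is uniformly transverse to the coordinate hyperplanes.

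Shrink $\U$ around $f$. By (S1) there is $T_0$ such that, for $g\in\U$, a point with $T_0$ iterates in $G$ in both directions lies in $G_*$. Likewise, a line with $T_0$ iterates in $\hG$ in both directions lies well inside $\C_1$. There is also a neighborhood $V_0$ of $\Lambda$ such that a backward orbit in $G$ starting in $V_0$ is contained in $G_*$.

\step{Step 1: distortion.} Say that an arc $I$ is \emph{ripe with delay $m$} for $g$ if $g^m(I)\in\J^r$ and $I,\dots,g^m(I)$ are tangent to $\hG$. We claim that there is $C_0$ with the following property. If $g\in\U$, $d_{C^0}(f,g)\le\delta$, and $I$ is ripe with $|I|\ge C_0\delta$, then every subarc $I'$ satisfies
\begin{equation}\label{e.dist}
\frac{|g^mI'|}{|g^mI|}\le C_0\,\frac{|I'|+\delta}{|I|}.
\end{equation}

Discarding a bounded number of iterates at both ends, we may assume that all iterates are short and admissible. Use exponential charts along the $g$-orbit of a point of $I$, and let $A_t$ be the derivative of $f$ at the origin of the $t$-th chart. The chord $v_t$ of the $t$-th iterate of a subarc satisfies
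\[
v_{t+1}=A_tv_t+O\big(|g^tI|\,|v_t|+\delta\big).
\]
Let $\xi_m$ be a linear form with kernel in the cone complementary to $\C_1$, and put $\xi_t=\xi_{t+1}\circ A_t$. Then $|\xi_t(v)|\asymp\|\xi_t\||v|$ on $\C_1$, and $\|\xi_t\|$ decreases exponentially in $t$. Moreover
\[
\xi_{t+1}(v_{t+1})=\xi_t(v_t)\big(1+O(|g^tI|)\big)+O(\delta\|\xi_t\|).
\]
Since $\sum_t|g^tI|$ is bounded, $|\xi_m(v_m)|/\|\xi_0\|$ lies between $|v_0|/C-C\delta$ and $C(|v_0|+\delta)$. Applying this to $I'$ and to $I$ gives \eqref{e.dist}.

\step{Step 2: avoiding walls.} Given $\rho$, the \emph{walls} are the hypersurfaces on which some coordinate of one of our charts belongs to $\rho\mathbb Z$. Given $\kappa$, let $\mathsf W_i$ be the open set where such a coordinate is within $i\kappa\rho$ of $\rho\mathbb Z$. There are constants $D,c,C$ such that an admissible arc of length at most $c\rho$ meets $\mathsf W_3$ in at most $D$ subarcs, each of length at most $C\kappa\rho$.

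Put $C_1=2C_0L^N/r$. For an integer $b$, put $\omega=rL^{-bN}/(4C_0)$, and let $N_1$ be minimal with $\lambda^{N_1}\omega\ge1$. Since $N_1=O(b)$, we can fix $b$ with $2^b\ge D(N_1+1)+2$. Put
\[
\ell=c\rho L^{-N_1}/(2C_1),
\]
and fix $\kappa$, independent of $\rho$, with $C\kappa\rho<\omega\ell$.

Suppose that $g\in\U$ and $d_{C^0}(f,g)\le\delta:=\omega\ell/C_0$, with $\rho$ small. Let $I$ be ripe with delay $m$ and $\ell/2\le|I|\le2C_1\ell$, and suppose that its iterates up to time $N_1$ are admissible. Prescribe a sequence of colors, and suppose that no terminal arc is met below.

Pull back to $I$ the $2^b$ descendants of $g^m(I)$ of depth $b$. By \eqref{e.dist}, the lengths of these subarcs and of the gaps around them are at least $\omega\ell$. The points of $I$ that visit $\mathsf W_3$ at times $0,\dots,N_1$ form at most $D(N_1+1)$ intervals, each shorter than $\omega\ell$. So two of the subarcs avoid $\mathsf W_3$ at all these times, and their $N_1$-th images have length at least $\ell$.

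In each of the two, pass to deeper descendants, and stop at the last one whose $N_1$-th image has length at least $\ell$. By \eqref{e.dist} this length is at most $C_1\ell$. We have thus found two subarcs of $I$ that avoid $\mathsf W_3$ up to time $N_1$, and whose $N_1$-th images are ripe with length in $[\ell,C_1\ell]$. We call this a \emph{basic step}.

Now fix $\eta>0$ small in terms of $\kappa$, $\ell/\rho$, $\omega$ and $\U$. It does not depend on $\rho$.

\step{Step 3: negative exponents.} Let $\mu$ be an ergodic measure on $\Lambda$ whose exponent along $E_{j+1}$ is negative. It is hyperbolic, with unstable dimension $j$. By Katok's lemma there are a periodic orbit of unstable dimension $j$ and a compact piece $S_\mu\subset V_0$ of its stable manifold with the following properties:
\begin{itemize}
\item $f(S_\mu)$ lies in the relative interior of $S_\mu$;
\item every admissible $j$-disc of radius $r_0$ centered near a certain point $z\in\operatorname{supp}\mu$ cuts $S_\mu$ transversally.
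\end{itemize}
Here $S_\mu$ is tangent to the complementary cone, because vectors of $\C_j$ are expanded near $\Lambda$. Discs centered near $f(S_\mu)$ therefore cut $S_\mu$ as well. So there is an open set $Y_\mu\supset\{z\}\cup f(S_\mu)$, with closure in $V_0$, such that all admissible $j$-discs of radius $r_0$ centered near $\overline{Y_\mu}$ cut the interior of $S_\mu$ with uniform transversality.

The maximal invariant set in $G\setminus\bigcup_\mu Y_\mu$ carries no measure with negative exponent along $E_{j+1}$. By compactness, there is a finite union $Y$ of the sets $Y_\mu$ with the following property: every invariant measure on the maximal invariant set $\Lambda_0$ in $G\setminus Y$ has exponent at least $-\eta/2$ along $E_{j+1}$. Add the corresponding periodic orbits to $\PP$, and let $S$ be the union of the corresponding sets $S_\mu$. The cocycle $e^\eta Df$ uniformly expands $E_{j+1}$ over $\Lambda_0$.

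\step{Step 4: the perturbation.} Let $\psi$ be a smooth $1$-periodic function with $|\psi|\le1$, $|\psi'|\le C/\kappa$, and $\psi'=1$ outside the $\kappa$-neighborhood of $\mathbb Z$. Let $(\chi_a)$ be a partition of unity on $\overline{G_*}$ subordinate to the charts. Let $\chi$ be a smooth function with values in $[0,1]$, equal to $0$ near $f(S)$ and to $1$ near $M\setminus Y$. Consider the vector field
\[
X=\chi\sum_a\chi_a\,\rho\,\big(\psi(x_1/\rho),\dots,\psi(x_d/\rho)\big),
\]
where each term is written in its own chart. Let $\varphi$ be its time-$\eta$ map, and put $g=\varphi\circ f$.

For small $\rho$, the map $\varphi$ is within $C\eta/\kappa$ of the identity in $C^1$, and within $C\eta\rho$ in $C^0$. By the choice of $\eta$, we have $g\in\U$ and Step 2 applies. Also $g=f$ near $S$, so the new periodic orbits and the pieces $S$ of their stable manifolds are unchanged.

On $G_*\setminus\mathsf W_1$ we have $DX=\chi\,\mathrm{Id}+O(\rho)$. Therefore
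\[
Dg(x)=e^\eta Df(x)+o(1)\quad\text{whenever } g(x)\text{ is near }\Lambda_0\text{ and outside }\mathsf W_2 .
\]
The cocycle $e^\eta Df$ has the same invariant cones as $Df$. So we can fix a compact neighborhood $V\subset G_*$ of $\Lambda_0$ such that, for all small $\rho$, the bundle $E_{j+1}$ of $g$ is uniformly expanded on the maximal invariant set in $G\cap V\setminus\mathsf W_2$. Let $\hG'$ be the set of lines of $\hG\cap\C_1$ based in $V\setminus\mathsf W_2$. Then (S1) holds at level $j+1$, and so does (iii).

\step{Step 5: the new sieve.} There is $T_2\ge T_0$ such that, for small $\rho$, a point with $T_2$ iterates under $g$ in $G\setminus Y$ in both directions lies well inside $V$. The delays of ripe arcs with length in $[\ell/2,2C_1\ell]$ lie in an interval $[m_1,m_2]$, where $m_1\to\infty$ as $\rho\to0$. Fix $\rho$ small, so that in particular $m_1>2T_2+N_1$.

Let $\J'$ consist of the arcs $I$ with $\ell\le|I|\le C_1\ell$ for which there is $m$ such that:
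\begin{itemize}
\item $g^m(I)\in\J^{r/2}$;
\item for $-T_2\le t\le m$, the arc $g^t(I)$ avoids $Y$ and its tangent lines are $r$-inside $\hG$;
\item for $1\le t\le m$, the arc $g^t(I)$ is at distance at least $r$ from $Z$.
\end{itemize}
Put $Z'=Z$, and let $N'$ be a multiple of $N_1$ larger than $m_2+T_2+N$.

Let $T_3$ be much larger than $N'+m_2+bN$. Consider the points whose $g$-orbit stays $r/2$-inside $G$ until, at some time in $[0,T_3]$, it either enters $\overline Y$ or is $r$-inside $H$. Let $H'$ be a small open neighborhood of this set of points, and take $r'$ very small.

Let $I\in(\J')^{r'}$ be non-terminal. It is ripe, and it satisfies the conditions above with margin $r/2$ for $t\ge0$. Up to time $T_3$, the chains of $\Sigma$ issued from $g^m(I)$ meet neither $Y$ nor a terminal arc. Consequently, the iterates that we use below are admissible and lie well inside $V$. At times up to $T_2$ this follows by comparison with a nearby arc of $\J'$, and at later times from the definition of $T_2$.

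Perform $N'/N_1$ basic steps, keeping both subarcs at the first step and one at each later step. Do this first with all colors blue, and then with the first color red and the others blue. We obtain four separated subarcs, away from the ends of $I$, which avoid $\mathsf W_3$ up to time $N'$.

Since $N'-T_2>m_2$, the conditions that define $\J'$ for their $N'$-th images involve only iterates inside the new chains of $\Sigma$. There the full margin $r$ holds. The red passage, if there is one, happens before time $N'$. So these images belong to $\J'$, and (S2) and (S3) hold. Let $\U'$ be a small neighborhood of $g$.

For (ii), follow a blue chain from $J$. If it meets $Y$ or a terminal arc within time $T_3$, the first alternative holds. Otherwise, as in Step 2, some descendant has a $T_2$-th image of length in $[\ell,C_1\ell]$, and this image is in $\J'$. Both alternatives persist on $\U'$.

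For (i), let $x\in H'$ have its backward orbit in $G$. Its orbit stays in $G$ until it enters $H$ or a small neighborhood of $\overline Y$, within a bounded time. In the first case we use that $H$ is an exit. In the second, the corresponding iterate of $W_j(x)$ contains an admissible disc of radius $r_0$. This disc cuts the continuation of $S$ with uniform transversality. By the inclination lemma, all its large iterates meet any given target, locally uniformly in the map.
\end{proof}

\section{Filling unstable manifolds: proof of the Main Theorem}\label{s.fill}

A sieve of level $j$ is \emph{complete} for $B$ on an open set $\V$ if there is $n_*$ such that
\[
g^n(W_j(x))\cap B_g\ne\emptyset
\]
for all $g\in\V$, all $n\ge n_*$ and all points $x$ of unstable arcs. The next proposition lowers by one the dimension of the manifolds that reach $B_g$.

\begin{proposition}\label{p.fill}
Let $\Sigma,\Sigma'$ be as in Proposition~\ref{p.next}, and let $B$ be a target on a non-empty open set $\V\subset\U'$. If $\Sigma'$ is complete for $B$ on $\V$, then $\Sigma$ is complete for $B$ on a non-empty open subset of $\V$.
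\end{proposition}

\begin{proof}
Take a smooth $f\in\V$. Shrink $\V$ so that the exit property of $H'$ holds on it with some $n_0$, and assume that $n_*\ge n_0$. Until Step 4, chains are chains of $\Sigma'$ for $f$. By (iii), Lemma~\ref{l.est} applies to them. By (S1), there is $\lambda_1>1$ such that $s_{j+1}(y,t)\ge c\lambda_1^t$ for orbit segments in $G'$.

\step{Step 1: points near a chain that reach $B_f$.} Fix $r_1>0$ much smaller than $r'$. We claim that there are $T_1,\eps>0$ and a compact set $B_0\subset B_f$ with the following property. Suppose that the orbit of $y$ follows a chain until the chain's last arc, reached at a large time $e$. Let $n_*\le a\le n_*+N'$. Then there are $t_1\in[e-T_1,e]$ and a point $w$ such that
\begin{equation}\label{e.hole}
d(f^tw,f^ty)\le \frac{Cr_1}{s_{j+1}(f^ty,t_1-t)}\quad(0\le t\le t_1),
\qquad f^{e+a-t_1}\big(\B(f^{t_1}w,\eps)\big)\subset B_0 .
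\end{equation}

To see this, take an admissible $(j+1)$-disc of radius $r_1$ centered at $y$. For large $t$, its $t$-th image contains a disc $\Delta_t$ of radius $r_1$ centered at $f^ty$. By Lemma~\ref{l.est}(a),(b), every $w\in f^{-t_1}(\Delta_{t_1})$ satisfies the first condition in \eqref{e.hole}.

If the claim failed, there would be counterexamples with $e,T_1\to\infty$, $\eps\to0$ and $B_0$ exhausting $B_f$. Along a subsequence, $a$ is constant and $f^ey$ converges to a point $x$ of an unstable arc. For each $T$, the discs $\Delta_{e-T}$ then converge to the local manifold of $f^{-T}x$ in $W_{j+1}(f^{-T}x)$. By completeness, the image of one of these local manifolds under $f^{T+a}$ meets the open set $B_f$. This is a contradiction.

\step{Step 2: a random perturbation.} Let $\rho$ be small. Put $n_2=\lceil C_2\log(1/\rho)\rceil$, and let $p$ be a multiple of $N'$ close to $C_3n_2$. The large constants $C_2$ and then $C_3$ are independent of $\rho$. Put $m=p+n_2$.

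Take a maximal $\rho$-separated set of sites. For each site $z$ with $\B(z,3\rho)\subset Z$, choose a vector $v_z\in T_zM$ independently, as follows. With probability $1/2$ it is zero. Otherwise it is uniform in the ball of radius $2^{-i}\rho^2$, where $i$ is uniform among the integers in $[0,2n_2\log_2L]$. Extend $v_z$ to a vector field that is constant on $\B(z,3\rho/2)$ in exponential coordinates, and is cut off to vanish outside $\B(z,2\rho)$. Let $\varphi$ be the time-one map of the sum of these fields, and put $g=\varphi\circ f$.

The map $\varphi$ is supported in $Z$ and is $O(\rho)$-close to the identity in $C^1$. So $g\in\V$, and $g=f$ along blue chains.

We claim that for some choice of the $v_z$ the following holds. For every $J\in(\J')^{r'}$ and every $n\in[m,m+N']$, there are $x\in J$ and a time $t$, such that the $g$-orbit of $x$ stays $r'/2$-inside $G'$ up to time $t$ and one of the following is true.
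\begin{enumerate}
\item[($\alpha$)] We have $t\le n-n_0$, and $g^tx$ is $r'/4$-inside $H'$.
\item[($\beta$)] We have $t\ge p$, and every admissible $j$-disc of radius $r_0$ centered within $h_*$ of $g^tx$ has a point that $g^{n-t}$ sends into $B_1$.
\end{enumerate}
Here $h_*>0$ and the compact set $B_1\subset B_g$ do not depend on $J$ or $n$.

\step{Step 3: proof of the claim.} Follow a blue chain from $J$ up to time $p$. If it meets a terminal arc, then ($\alpha$) holds. Otherwise choose a point $x_J$ in its last descendant. Partition $M$ into $O(L^{pd})$ cells of diameter at most $L^{-p}$, and group these arcs $J$ according to the cell containing $x_J$. Fix $n$, a group, and one arc $J^*$ of the group.

Continue the chain of $J^*$ by a red child. At some time $t_0\in(p,p+N']$, this gives an arc $\Gamma$ that is $r'$-inside $Z$. Continue with blue children only, until a terminal arc is met or until the last renewal time, a multiple of $N'$, not exceeding $n-n_*$.

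There are $\alpha_0>0$ and at least $\rho^{-\alpha_0}$ points $y\in\Gamma$, pairwise $10\rho$ apart, each of which follows such a chain and either reaches the last renewal time or arrives $r'/2$-inside $H'$. To see this, let $k$ be maximal with $L^{-(k+1)N'}\ge\rho^{1/2}$. If no terminal arc appears within $k$ blue steps, take one point in each of the $2^k$ descendants. If one does appear, the points of $\Gamma$ that it carries $r'/2$-inside $H'$ include an interval of length at least $c\rho^{1/2}$, and we take the points there.

Fix one of these points $y$, and put $y_0=f^{-t_0}y$. By Lemma~\ref{l.est}(a),(b), the descendant containing $y_0$ and $x_{J^*}$ has length at most $C/s_1(y_0,p)$. Hence every $J$ in the group passes within $h_0=C/s_1(y_0,p)$ of $y_0$, at a point far from its ends. Put $\tau_1=\max(\tau,\lambda^{-1})$. For $t\le t_0$, Lemma~\ref{l.est}(a) gives $h_0\,s_2(y_0,t)\le C\tau_1^p$. So Lemma~\ref{l.est}(c), with $k=1$, gives a point $x\in J$ with
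\begin{equation}\label{e.close}
d(f^tx,f^ty_0)\le C\tau_1^p,\qquad 0\le t\le t_0 .
\end{equation}
We choose $C_3$ so that $\tau_1^pL^{n_2}\to0$ as $\rho\to0$. The orbit of $x$ avoids $Z$ at times $1,\dots,t_0-1$, so $g^{t_0}x=\varphi(f^{t_0}x)$.

Suppose first that $y$ is carried into $H'$. Call $y$ \emph{successful} if $v_z=0$ for all sites within $4\rho$ of $y$. In that case, by \eqref{e.close}, the $g$-orbit of $x$ follows the $f$-orbit of $y$ into $H'$, and ($\alpha$) holds.

Otherwise, apply Step 1 to $y$, with $t_0+e+a=n$. Put
\[
b=s_{j+1}(y,t_1),\qquad h=\eps'/b,
\]
where $\eps'$ is a small constant independent of $\rho$. For large $C_2$ we have $\rho^{-3}\le b\le L^{n_2+N'}$, and $d(y,w)\le C/b$. Let $z$ be a site within $\rho$ of $y$. Call $y$ \emph{successful} if $v_z$ is within $h$ of $w-y$, computed in exponential coordinates at $z$, and the vectors at the other sites within $4\rho$ of $y$ vanish.

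In that case $g^{t_0}x$ is within $Ch$ of $w$, by \eqref{e.close}. Since $E_{j+1}$ is expanded, Lemma~\ref{l.est}(a),(b) give
\[
h\sum_{t\le t_1}s_{j+1}(w,t)\le C\eps'.
\]
By Lemma~\ref{l.est}(c), every admissible $j$-disc of radius $r_0$ centered within $h$ of $g^{t_0}x$ has a point whose $f$-orbit stays within $C\eps'$ of that of $w$ up to time $t_1$. For small $r_1$ and $\eps'$, this orbit avoids $Z$ at times $1,\dots,t_1$, so it is a $g$-orbit, and it ends in $\B(f^{t_1}w,\eps)$. A bounded number of iterates remain, and $g\to f$ as $\rho\to0$. So \eqref{e.hole} gives ($\beta$), where $B_1$ is a small compact neighborhood of $B_0$ and $h_*=\eps'L^{-n_2-N'}$.

In both cases, $y$ is successful with probability at least $c/\log(1/\rho)$. In the second case this is because one of the available radii $2^{-i}\rho^2$ is comparable to $1/b$ and exceeds $2d(y,w)$. One successful point serves the whole group, and the trials for different points $y$ are independent. So the probability that the claim fails is at most
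\[
CL^{pd}\,(N'+1)\,\Big(1-\frac c{\log(1/\rho)}\Big)^{\rho^{-\alpha_0}} .
\]
Since $p=O(\log(1/\rho))$, this tends to $0$ with $\rho$. The claim follows.

\step{Step 4: conclusion.} The claim involves a bounded number of iterates and has uniform margins. So it holds, with smaller margins, for all $g'$ in a neighborhood of $g$. Let $J_0$ be an unstable arc of $\Sigma$ for such a map $g'$. Let $x_0\in J_0$ and $n\ge n_1+m+N'$.

Apply (ii). In the first alternative, the exit property shows that $g'^n(W_j(x_0))$ meets $B_{g'}$. In the second, follow a chain of $\Sigma'$ until the remaining time lies in $[m,m+N']$. If a terminal arc is met on the way, use the exit property again. If not, apply the claim to the arc reached.

Every point considered lies in an iterate of $J_0\subset W_j(x_0)$ and has its backward orbit in $G$. In case ($\alpha$) we conclude by the exit property. In case ($\beta$), property (iii) shows that the corresponding iterate of $W_j(x_0)$ contains an admissible disc of radius $r_0$ centered at $g'^tx$. In all cases $g'^n(W_j(x_0))$ meets $B_{g'}$.
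\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.leaves}]
We first work in the setting of \S\ref{ss.setting}. By Propositions~\ref{p.one} and~\ref{p.next}, every non-empty open subset of $\U_0$ contains a non-empty open set $\U$ carrying sieves $\Sigma_1,\dots,\Sigma_d$, each obtained from the previous one.

At level $d$ the maximal invariant set is uniformly expanding, so it is a finite union of sources. Add them to $\PP$, and shrink $\U$ so that no other sources appear in that region. For $x$ in an unstable arc of $\Sigma_d$, the manifold $W_d(x)$ is the unstable manifold of one of these sources. Thus $\Sigma_d$ is complete for every target.

Let $B$ be a finite union of elements of a countable basis of $M$. Let $\U_B\subset\U$ be the open set of maps for which $B$ is a target. Apply Proposition~\ref{p.fill} $d-1$ times. It shows that $\Sigma_1$ is complete for $B$ near every map of an open and dense subset of $\U_B$.

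Let $g$ be such a map, let $W\subset K_g$ be a strong unstable leaf, and put $X=\overline W$. For every $k$, the leaf $g^{-n_*-kN}(W)$ contains an arc of the first sieve. Its chains never stop, since $H\cap K_g=\emptyset$. Letting $k\to\infty$, we obtain an unstable arc in $g^{-n_*}(X)$. For a point $x$ of this arc,
\[
W_1(x)\subset W^{uu}(x)\subset g^{-n_*}(X).
\]
By completeness $X$ meets $B_g$. Since $X\subset K_g$, it meets $B$.

So for generic $g\in\U$, the closure $X$ of any leaf contained in $K_g$ meets every target in our countable family. Suppose that $X$ contained none of the manifolds $W^u(p_g)$, $p\in\PP$. For each $p$ we could then choose a basic open set that meets $W^u(p_g)$ and misses $X$. Their union would be a target disjoint from $X$, a contradiction. The sets $\U$ have dense union in $\U_0$, so the conclusion of the theorem holds for $K_g$, for generic $g\in\U_0$.

Now let $U^\circ$ be the closure of a finite union of basic open sets, and let $1\le u<d$. Consider the maps whose maximal invariant set in $U^\circ$ has a strong unstable bundle of dimension $u$. They form an open set. Each of them has a neighborhood $\U_0$ as in \S\ref{ss.setting}, on which that maximal invariant set is contained in $K_g$. There are countably many pairs $(U^\circ,u)$, and every set $K$ as in the theorem lies in one of these maximal invariant sets. If $E^{uu}=T_KM$, then $K$ consists of finitely many sources and there is nothing to prove.
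\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.leaves}]
(1) Let $X\subset Q$ be minimal among the non-empty compact unions of leaves. It is the closure of each of its leaves, so it is connected. By Theorem~\ref{t.leaves}, it contains $W^u(p)$ for some periodic point $p$. The iterates of $X$ are minimal too, so any two of them are equal or disjoint. There are finitely many, because $p\in X$. By Theorem~\ref{t.generic}(1), $Q$ is the homoclinic class of the orbit of $p$, so these iterates cover $Q$. They are therefore its connected components.

(2) Suppose that $Q\ne M$. Let $K$ be the maximal invariant set in a small compact neighborhood of $Q$, and let $p_1,\dots,p_k$ be given by Theorem~\ref{t.leaves}. Choose a trapping region $V$ with $Q\subset V\ne M$, whose closure lies in that neighborhood, and which contains no $p_i$ outside $Q$. Choose a trapping region $V'$ for $f^{-1}$ with $Q\subset V'$ and $\overline{V'}\subset V$.

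Since $M$ is connected, $V\setminus\overline{V'}$ is non-empty. It is a trapping region for $f$. Its maximal invariant set is a non-empty compact subset of $K$ that contains the leaves of its points. So it contains some $p_i$. But then $p_i\in V\setminus Q$, a contradiction.
\end{proof}

\noindent\textbf{Proof of the Main Theorem.} Let $f$ be generic, and suppose that $\Omega(f)$ contains an open ball. A connected subset of the chain recurrent set lies in a single chain recurrence class, so the ball lies in one class $Q$. By Theorem~\ref{t.generic}(1), the ball contains a periodic point and $Q$ is a homoclinic class.

Apply Theorem~\ref{t.generic}(2) to points of the ball, for $f$ and for $f^{-1}$. It shows that $Q$ is a quasi-attractor for both maps. By Theorem~\ref{t.generic}(3), $Q$ has a dominated splitting into two bundles. Since $\dim M=3$, one of them is a line. By Theorem~\ref{t.generic}(4), this line is a strong unstable bundle for $f$ or for $f^{-1}$. Corollary~\ref{c.leaves}(2), which we may assume for both maps, gives $Q=M$. Homoclinic classes are transitive, so $f$ is transitive. \qed

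\end{document}
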